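# Split-F-regular rings in function fields: the Krull property, and Noetherianity in complexity at most three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Datta, Schwede and Tucker proved that a split-$F$-regular monoid algebra inside a Laurent polynomial ring is finitely generated. This is the complexity zero case of the conjecture that split-$F$-regular subalgebras of function fields are Noetherian. We prove the conjecture for multigraded rings of any dimension and of complexity at most two, and of complexity three when $p>5$. For ungraded rings we prove it in transcendence degree at most two, and in transcendence degree three when $p>3$. With no restriction on dimension or characteristic, we show that every ring in the conjecture is a Krull domain. We also reduce the whole conjecture to log resolution and finite generation of adjoint rings.

## 1. Introduction

A domain $R$ of characteristic $p>0$, not assumed Noetherian, is *split-$F$-regular* if for every $0\ne c\in R$ there are $e>0$ and an $R$-linear map $F^e_*R\to R$ sending $F^e_*c$ to $1$. The following conjecture is recorded in [DST].

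**Conjecture.** A split-$F$-regular $k$-subalgebra of a function field over a perfect field $k$ is Noetherian.

### Previous results

Datta and Smith proved the conjecture for valuation rings [DS1]. Datta, Schwede and Tucker proved it for algebras $k[S]$, where $S$ is a submonoid of a lattice [DST].

Some rings built from a given variety of dimension at most three are covered by the minimal model program. Divisorial symbolic Rees algebras of klt threefolds with $p>5$ are an example [Bi, DW]. In higher dimension, finite generation is still only expected for section rings of big divisors on globally $F$-regular varieties; see [LP]. I know of no earlier result for arbitrary split-$F$-regular subalgebras, even in transcendence degree two.

### New results

Throughout, $k$ is an $F$-finite field of characteristic $p$. A *function field* is a finitely generated extension of $k$. *Graded* means graded by a free abelian group $M$ of finite rank, with $k$ in degree $0$. The trivial grading $M=0$ is allowed. The *complexity* of a graded domain is the transcendence degree over $k$ of its field of homogeneous fractions of degree $0$.

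**Theorem A.** *Let $R$ be a graded split-$F$-regular $k$-algebra of complexity $d$ whose fraction field is a function field. Assume*

$$d\le 2,\qquad\text{or}\qquad d=3\ \text{ and }\ p>5. \tag{$*$}$$

*Then $R$ is Noetherian, $F$-finite and finitely generated over $R_0$. All its local rings are essentially of finite type over $k$.*

*The same conclusions hold in two further cases:*

1. *$d=3$, $p=5$, $k$ is perfect and $M=0$;*
2. *$d$ and $p$ are arbitrary, provided log resolution $(\mathrm{Res}_d)$ and finite generation of adjoint rings $(\mathrm{FG}_d)$, stated in §6, hold over $k$.*

The case $d=0$ contains the main theorem of [DST] over every field $k'$. Indeed, $\mathbb F_p[S]$ is a direct summand of $k'[S]$, so it inherits split-$F$-regularity. The case $M=0$ proves the Conjecture in transcendence degree at most two, and in transcendence degree three for $p>3$.

The next theorem holds in every dimension and characteristic.

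**Theorem B.** *Let $R$ be a split-$F$-regular $k$-algebra whose fraction field $L$ is a function field.*

1. *$R$ is a Krull domain. If $X$ is a normal variety with function field $L$, then all but finitely many of the rings $R_{\mathfrak p}$ with $\operatorname{ht}\mathfrak p=1$ are local rings of prime divisors on $X$. For a suitable projective $X$, all of them are.*
2. *There is a regular, globally $F$-regular variety $U$ with function field $L$ such that $A=H^0(U,\mathcal O_U)$ lies in $R$, and $R_{\mathfrak m}$ is a localization of $A_{\mathfrak m}$ for every maximal ideal $\mathfrak m\subset A$.*

*Consequently the Conjecture is equivalent to its special case $R=H^0(U,\mathcal O_U)$, with $U$ regular and globally $F$-regular.*

Section 7 gives applications to graded rings of valuations, symbolic Rees algebras and four-dimensional pl-flips. It also shows that "split" cannot be weakened to "pure" in complexity one, although it can for monoid algebras.

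The Conjecture is not settled here in complexity at least four, or in the remaining small characteristic cases of complexity three.

## 2. Preliminaries

### Maps

Write $q=p^e$. For a domain $R$, let $\mathcal C_e(R)$ be the set of additive maps $\phi\colon R\to R$ with $\phi(a^qb)=a\phi(b)$. Such a map extends uniquely to the fraction field, and it preserves every localization of $R$.

Split-$F$-regularity says that each $c\neq0$ has $\phi(c)=1$ for some $e>0$ and some $\phi\in\mathcal C_e(R)$. Composing with a map that sends $1$ to $1$, we can make $e$ arbitrarily large.

### Divisorial valuations

Let $L$ be a function field of transcendence degree $n$. A discrete valuation of $L/k$ is *divisorial* if its residue field has transcendence degree $n-1$. Equivalently, it is the order of vanishing along a prime divisor on a normal projective model [KM, Lemma 2.45]. Finitely many such valuations appear on a common model.

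The next lemma is due to Datta and Smith [DS1, DS2]. We include the short proof.

**Lemma 2.1.** *Let $V\supset k$ be a discrete valuation ring of $L$. If $\phi(V)\subset V$ for some nonzero $\phi\in\mathcal C_e(L)$, then $V$ is divisorial.*

*Proof.* Choose a basis $b_i\in V$ of $L$ over $L^q$. The map $x\mapsto(\phi(b_ix))_i$ embeds $F^e_*V$ in a finite free $V$-module. So $F^e_*V$ is free of rank $[L:L^q]=[k:k^q]q^n$. Reducing modulo the maximal ideal shows that this rank equals $q[\kappa:\kappa^q]$, where $\kappa$ is the residue field.

Since $\kappa$ is a directed union of function fields, $[\kappa:\kappa^q]\le [k:k^q]q^{\operatorname{trdeg}_k\kappa}$. Hence $\operatorname{trdeg}_k\kappa\ge n-1$. The reverse inequality holds for every nontrivial valuation. ∎

### The divisor of a map

Let $v$ be divisorial, with valuation ring $V$ and uniformizer $t$. The $F^e_*V$-module $\mathcal C_e(V)$ is free of rank one; let $\Phi$ be a generator. Each nonzero $\phi\in\mathcal C_e(L)$ has the form $\Phi(h\,\cdot)$ with $h\in L^*$. Put
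$$\delta_\phi(v)=\frac{v(h)}{q-1}.$$
We have $\phi(t^iV)\subset t^jV$ if and only if $i+v(h)\ge qj$. Therefore

$$\phi(t^{-g}V)\subset V\iff \delta_\phi(v)\ge \frac{g}{q-1}, \tag{2.1}$$

$$\phi(c)=1\ \Longrightarrow\ \delta_\phi(v)\le 1-\frac{v(c)}{q-1}. \tag{2.2}$$

On a normal model $X$ put $\Delta_\phi=\sum_E\delta_\phi(\operatorname{ord}_E)E$. This is the usual $\mathbb Q$-divisor attached to $\phi$ by duality for Frobenius [SS, §4]. It need not be effective.

If canonical divisors are chosen compatibly, then $(q-1)(K_X+\Delta_\phi)$ is the divisor of the same rational function on every model. Write $a(v,X,\Delta)$ for the log discrepancy. For every divisorial $v$ with a center on $X$, we get

$$K_X+\Delta_\phi\sim_{\mathbb Q}0,\qquad a(v,X,\Delta_\phi)=1-\delta_\phi(v). \tag{2.3}$$

We also use a standard estimate [Ko, Corollary 2.11]. If $X$ is regular, $E$ is a regular prime divisor, and the center of $v$ has codimension at least two, then

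$$a(v,X,0)\ge2,\qquad a(v,X,E)\ge1. \tag{2.4}$$

**Lemma 2.2.** *Let $R$ be a graded $k$-domain whose fraction field is a function field. Suppose a finitely generated subalgebra $R'\subset R$ contains a positive power of each homogeneous element. Then $R$ is finitely generated.*

*Proof.* The ring $R$ is integral over $R'$, so its fraction field is finite over that of $R'$. The integral closure of $R'$ in that field is a finite $R'$-module containing $R$. ∎

## 3. The Krull property

Let $R$ and $L$ be as in Theorem B. Call a subring of $L$ *stable* if it contains $R$ and is preserved by every $\phi\in\mathcal C_e(R)$, for all $e$. Let $\mathcal W$ be the set of stable valuation rings $V\ne L$.

**Lemma 3.1.** $R=\bigcap_{V\in\mathcal W}V$.

*Proof.* First, $R$ is completely integrally closed. Indeed, suppose $0\neq c\in R$ and $cx^n\in R$ for all $n\geq 0$. Choose $\phi$ with $\phi(c)=1$. Then $x=\phi(cx^q)\in R$.

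We now use a classical construction of Krull and Lorenzen. Identify nonzero fractional ideals $I,J$ when $(R:I)=(R:J)$, and denote the class of $I$ by $[I]$. Order the classes by
$$[I]\le[J]\iff (R:I)\subset(R:J).$$
Since $R$ is completely integrally closed, the classes form a lattice-ordered abelian group, with
$$[IJ]=[I]+[J],\qquad [I+J]=[I]\wedge[J]$$
[Bo, VII, §1]. Write $[x]=[xR]$. Then $x\in R$ if and only if $[x]\geq 0$.

Let $\phi\in\mathcal C_e(R)$ and $x\in L$, with $\phi(x)\neq0$. If $y$ and $yx$ lie in $R$, then
$$y\phi(x)=\phi(y^{q-1}\cdot yx)\in R.$$
Thus $(R:(R+Rx))\subset(R:R\phi(x))$, which says that

$$[\phi(x)]\ge 0\wedge[x]. \tag{3.1}$$

Let $f\in L\setminus R$. By Lorenzen's theorem [Lo], every lattice-ordered abelian group embeds, as a group and as a lattice, in a product of totally ordered groups. So there is a group and lattice homomorphism $\pi$ to a totally ordered group with $\pi[f]<0$.

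The function $v(x)=\pi[x]$ is a valuation, because $[x+y]\ge[x]\wedge[y]$. Its valuation ring contains $R$ and does not contain $f$. By (3.1), $v(\phi(x))\ge\min(0,v(x))$, so that ring is stable. ∎

**Lemma 3.2.** *Every $V\in\mathcal W$ is a divisorial discrete valuation ring.*

*Proof.* (Compare [DS1].) Let $v$ be the valuation of $V$. Let $0\ne c\in R$, and choose $\phi\in\mathcal C_e(R)$ with $\phi(c)=1$. We claim that

$$v(c)<q\,v(x)\quad\text{for every $x\in L^*$ with }v(x)>0. \tag{3.2}$$

Otherwise $c/x^q\in V$, and then $1/x=\phi(c/x^q)\in V$, which is false.

Every element of the value group is at most $v(c)$ for some nonzero $c\in R$. So (3.2) shows that the value group is archimedean, and hence embeds in $\mathbb R$. Now fix $c$ with $v(c)>0$. By (3.2), the positive values are bounded away from $0$. So $v$ is discrete, and Lemma 2.1 applies. ∎

**Lemma 3.3.** *Let $X$ be a normal variety with function field $L$. All but finitely many members of $\mathcal W$ are local rings of prime divisors on $X$.*

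*Proof.* Suppose $V_1,V_2,\dots$ are distinct exceptions, with normalized valuations $v_i$. By (2.1), $\delta_\phi(v_i)\ge0$ for all $i$ and all nonzero $\phi\in\mathcal C_e(R)$. We will contradict this.

Fix a nonprincipal ultrafilter on the indices, and let "almost all" refer to it. Put
$$V=\{x\in L: x\in V_i\text{ for almost all }i\}.$$
This is a stable valuation ring. Each finitely generated $k$-subalgebra of $V$ lies in almost all $V_i$.

*Case 1: $V=L$.* Take a nonzero $\phi\in\mathcal C_e(R)$. Take a nonempty regular affine open set $X'\subset X$ on which $\Delta_\phi=0$. Almost all $v_i$ have a center on $X'$. That center has codimension at least two, by the choice of the $V_i$. Then (2.3) and (2.4) give $\delta_\phi(v_i)\le-1$, a contradiction.

*Case 2: $V\ne L$.* By Lemma 3.2, $V$ is the local ring of a prime divisor $E$ on a normal model $X'$. Choose $0\neq c\in R$ with $\operatorname{ord}_E c>0$, and choose $\phi\in\mathcal C_e(R)$ with $\phi(c)=1$. By (2.2),
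$$\delta:=\delta_\phi(\operatorname{ord}_E)<1.$$

Shrink $X'$ around the generic point of $E$ so that $X'$ is affine and regular, $E=\operatorname{div}(t)$ is regular, and $\Delta_\phi=\delta E$. The coordinate ring of $X'$ lies in $V$, while $1/t\notin V$. So almost all $v_i$ have a center on $X'$ and satisfy $v_i(t)>0$. For at most one $i$ is this center the generic point of $E$. For the others, (2.3) and (2.4) give
$$1-\delta_\phi(v_i)=a(v_i,X',E)+(1-\delta)\,v_i(t)>1.$$
This is again a contradiction. ∎

**Proof of Theorem B(1).** By Lemmas 3.1 and 3.2, $R$ is the intersection of the discrete valuation rings in $\mathcal W$. By Lemma 3.3, each element of $L^*$ is a unit in all but finitely many of them. So $R$ is a Krull domain.

Its height one localizations are stable valuation rings, so they belong to $\mathcal W$ and Lemma 3.3 applies to them. The finitely many exceptions on a projective model are divisorial, so they appear on a higher model. ∎

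## 4. Passing to the torus quotient

In §§4–6, $R$ is a graded split-$F$-regular $k$-algebra of complexity $d$ whose fraction field $L$ is a function field.

Replace $M$ by the subgroup generated by the degrees that occur. Inverting the nonzero homogeneous elements of $R$ gives a Laurent polynomial ring
$$K[M]=\bigoplus_{m\in M}K\chi^m,$$
where $K$ is a function field of transcendence degree $d$.

We first describe $R$ by divisors on a model of $K$. For finitely generated algebras, such descriptions are due to Altmann and Hausen [AH].

Let $\mathcal P$ be the set of normalized valuations attached to homogeneous height one primes of $R$. A height one prime containing a nonzero homogeneous element is homogeneous, since its homogeneous elements generate a prime ideal. So the other height one primes impose no condition on homogeneous fractions. For $f\in K^*$, we get
$$f\chi^m\in R\iff w(f)+u_w(m)\ge0\ \text{ for all }w\in\mathcal P,$$
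where $u_w(m)=w(\chi^m)$ is linear in $m$.

For $w\in\mathcal P$ we also have

$$w\Big(\sum_m f_m\chi^m\Big)=\min_m w(f_m\chi^m). \tag{4.1}$$

To see this, let $\mathfrak p$ be the prime of $w$. It contains a homogeneous uniformizer, so we may assume the minimum is $0$. The ideals of denominators of the terms are homogeneous and not contained in $\mathfrak p$. So a homogeneous element of $R\setminus\mathfrak p$ clears all denominators. The resulting sum has a homogeneous component outside $\mathfrak p$, so it lies outside $\mathfrak p$.

Take a normal projective model $Y_0$ of $K$, and put $T=\operatorname{Spec}k[M]$. By Theorem B(1), all but finitely many $w\in\mathcal P$ are prime divisors on $Y_0\times T$. For these, $u_w=0$. They must then be nontrivial on $K$, so they have the form $E\times T$. In particular, the set $\mathcal P_0$ of those $w\in\mathcal P$ that are trivial on $K$ is finite.

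For $w\notin\mathcal P_0$, write $w|_K=b_wv_w$, with $b_w$ a positive integer and $v_w$ normalized. The residue field of $w$ has transcendence degree at most $\operatorname{rank}M$ over that of $v_w$. Since $w$ is divisorial, so is $v_w$.

Fix a normal projective model $Y$ of $K$ on which every $v_w$ is a prime divisor. Any higher normal projective model will do as well. Let $\mathcal S$ be the set of these prime divisors. Define
$$\sigma=\{m\in M_{\mathbb R}:u_w(m)\ge0\text{ for all }w\in\mathcal P_0\},$$
$$\mathcal D(m)=\sum_{E\in\mathcal S}\Big(\min_{v_w=\operatorname{ord}_E}\frac{u_w(m)}{b_w}\Big)E.$$
Only finitely many $u_w$ are nonzero, so we have proved the following.

**Proposition 4.1.** *The cone $\sigma$ is rational polyhedral. It is a finite union of rational polyhedral cones on each of which the $\mathbb Q$-divisor $\mathcal D(m)$ is linear in $m$. For $f\in K^*$, we have $f\chi^m\in R$ if and only if $m\in\sigma$ and $\operatorname{div}f+\mathcal D(m)$ has nonnegative coefficient along every $E\in\mathcal S$.*

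If $d=0$, this says $R=K[\sigma\cap M]$ with $K/k$ finite. Gordan's lemma then gives Theorem A for $d=0$, and so a new proof of the theorem of [DST]. From now on assume $d\ge1$.

Next we descend splittings to $K$. For torus actions on varieties, compare [AIS].

**Lemma 4.2.** *For every effective Weil divisor $G=\sum g_EE$ on $Y$, there are $e>0$ and $\psi\in\mathcal C_e(K)$ such that $\psi(1)=1$ and $\psi$ maps $\mathcal O_Y(G)$ into $\mathcal O_Y$ at the generic point of every $E\in\mathcal S$.*

*Proof.* For each component $E$ of $G$ lying in $\mathcal S$, write a uniformizer at $E$ as $c_E/c'_E$, with $c_E,c'_E\in R$ homogeneous. Put $c=\prod c_E^{g_E}$. Then $w(c)\ge b_wg_E$ whenever $v_w=\operatorname{ord}_E$.

Choose $\phi\in\mathcal C_e(R)$ with $\phi(c)=1$. It preserves the localization $K[M]$. For $f\in K$, let $\psi(f)$ be the degree zero component of $\phi(cf)$. Then $\psi\in\mathcal C_e(K)$ and $\psi(1)=1$.

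Let $E\in\mathcal S$, and choose $w$ with $v_w=\operatorname{ord}_E$. If $\operatorname{ord}_Ef\ge-g_E$, then $w(cf)\ge0$. Hence $w(\phi(cf))\ge0$. By (4.1), $w(\psi(f))\ge0$. ∎

## 5. Reduction to an open subvariety

Infinitely many prime divisors of $Y$ may lie outside $\mathcal S$. We show that all but finitely many of them contribute only a localization.

Call a dense open set $U\subset Y$ *admissible* if it contains the generic point of every $E\in\mathcal S$. This property survives deleting finitely many prime divisors not in $\mathcal S$, or a closed set of codimension at least two. For admissible $U$ put
$$R^U=\bigoplus_{m\in\sigma\cap M}H^0\big(U,\lfloor\mathcal D(m)\rfloor\big)\chi^m\subset R,\qquad A=H^0(U,\mathcal O_U)=R^U_0.$$
The set $R^U$ is a subring because $\mathcal D$ is superadditive.

**Proposition 5.1.** *For every sufficiently small admissible $U$ and every maximal ideal $\mathfrak m\subset A$, the ring $R_{\mathfrak m}$ is obtained from $R^U_{\mathfrak m}$ by inverting elements of degree zero.*

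The determinant argument in Step 3 is modelled on the counting of Frobenius summands in Polstra's work on torsion in class groups [Po].

*Proof.* **Step 1: an alteration.** By [dJ], there is a generically finite surjective morphism $\pi\colon Y'\to Y$ from a regular projective variety. Let $K'$ be its function field. Let $Y^\circ\subset Y$ be a regular open set over which $\pi$ is finite and whose complement has codimension at least two.

For a Weil divisor $P$ on $Y$, let $P'$ be the closure in $Y'$ of $\pi^*(P|_{Y^\circ})$. The map $P\mapsto P'$ is additive. Divisors on $Y'$ modulo numerical equivalence form a finitely generated group. So there are prime divisors $E_1,\dots,E_s\notin\mathcal S$ with the following property. For each prime divisor $E\notin\mathcal S$, there are integers $n_i$ such that

$$P=E-\sum n_iE_i\quad\text{satisfies}\quad P'\equiv0. \tag{5.1}$$

Fujita's vanishing theorem [Ke, Theorem 1.5] says that a coherent sheaf on a projective scheme has no higher cohomology after twisting by a fixed high power of an ample line bundle and by any nef line bundle. Apply it to the ideal of the diagonal in $Y'\times_kY'$. We obtain an effective ample divisor $H$ on $Y'$ such that

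$$H^0(Y',H+Q)\otimes_k H^0(Y',H-Q)\to H^0(Y',2H)\ \text{ is surjective for all }Q\equiv0. \tag{5.2}$$

**Step 2: the choice of $U$.** Choose a $K$-linear map $\rho\colon K'\to K$ with $\rho(1)=1$. Choose an effective divisor $G$ on $Y$ with $\rho(\pi_*\mathcal O_{Y'}(2H))\subset\mathcal O_Y(G)$. Take $\psi\in\mathcal C_e(K)$ from Lemma 4.2.

By (2.1), the inclusion $\psi(\mathcal O_Y(G))\subset\mathcal O_Y$ fails along only finitely many prime divisors, and none of them is in $\mathcal S$. Let $U\subset Y^\circ$ be any admissible open set disjoint from these divisors and from $E_1,\dots,E_s$. Then $\theta=\psi\circ\rho$ satisfies
$$\theta(1)=1,\qquad \theta(f^qx)=f\theta(x)\ \ (f\in K),\qquad \theta\big(\pi_*\mathcal O_{Y'}(2H)|_U\big)\subset\mathcal O_U.$$

**Step 3: a determinant.** Fix $\mathfrak m$, and fix a prime divisor $E\notin\mathcal S$ that meets $U$. We claim that there are $g\in A\setminus\mathfrak m$ and $f_E\in K^*$ such that $\operatorname{div}f_E$ is a positive multiple of $E$ on $U_g=\{g\neq0\}$.

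Take $P$ as in (5.1), so that $P|_U=E|_U$. Put $r=[K':K^q]$, and let $0\le i\le r$. By (5.2), $1$ is a sum of products $st$ with
$$s\in H^0(Y',H+qiP'),\qquad t\in H^0(Y',H-qiP').$$
The elements $\theta(st)$ lie in $A$ and sum to $1$. So we can choose one such pair $s_i,t_i$ with $\theta(s_it_i)\notin\mathfrak m$.

Put $x_{ij}=\theta(s_it_j)$. If $h$ is a local equation of $E$ on $U$, then $h^{q(i-j)}s_it_j$ is a local section of $\pi_*\mathcal O_{Y'}(2H)$. So $h^{i-j}x_{ij}$ is regular. That is,
$$x_{ij}\in H^0(U,(i-j)E).$$

The $r+1$ elements $s_i$ are linearly dependent over $K^q$, so $\det(x_{ij})=0$. Each term $\prod_i x_{i,\tau(i)}$ of the determinant lies in $A$, and the diagonal term is not in $\mathfrak m$. Hence
$$g=\prod_ix_{i,\tau(i)}\notin\mathfrak m$$
for some permutation $\tau\ne\mathrm{id}$.

The divisors $\operatorname{div}x_{i,\tau(i)}+(i-\tau(i))E$ are effective on $U$ and sum to $\operatorname{div}g$. So each is zero on $U_g$. Choose $i$ with $\tau(i)>i$, and put $f_E=x_{i,\tau(i)}$. This proves the claim.

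**Step 4: conclusion.** Poles along components of $\operatorname{div}g$ can be cleared by a power of $g$. So $f_E\in A_g$. Since $E\notin\mathcal S$, Proposition 4.1 also gives $f_E^{-1}\in R_g$.

Let $f\chi^m\in R$ be nonzero. On $U$, the divisor $\operatorname{div}f+\mathcal D(m)$ is negative along only finitely many prime divisors $E$, all outside $\mathcal S$. Multiplying by high powers of the corresponding $f_E$ puts $f\chi^m$ in $R^U_{\mathfrak m}$. So $R_{\mathfrak m}$ is obtained from $R^U_{\mathfrak m}$ by inverting all the $f_E$. ∎

**Corollary 5.2.** *Let $U$ be as in Proposition 5.1. If $R^U$ is Noetherian, so is $R$. If $R^U$ is finitely generated over $k$, then all conclusions of Theorem A hold.*

*Proof.* For every ideal $I\subset R$ we have $I=(I\cap R^U)R$. We also have $R=R_0\cdot R^U$ and $F_*R=R\cdot F_*R^U$. These are equalities of $A$-modules, and each holds after localizing at any $\mathfrak m$, by Proposition 5.1. They give Noetherianity, finite generation over $R_0$ and $F$-finiteness, respectively.

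For a prime $\mathfrak p\subset R$, choose $\mathfrak m\supset\mathfrak p\cap A$. Then $R_{\mathfrak p}$ is a localization of $R_{\mathfrak m}$, and hence of $R^U$. ∎

**Proof of Theorem B(2).** Take $M=0$, so that $K=L$ and $R^U=A$. If $d=0$, then $R=L$ and there is nothing to prove.

Otherwise choose an effective divisor $G$ on $Y$ whose complement is affine and regular. Apply Lemma 4.2. After shrinking the regular open set $U$ of Proposition 5.1, the map $\psi$ splits $\mathcal O_U\to F^e_*\mathcal O_U(G)$. The variety $U\setminus G$ is open in a regular affine variety, so it is globally $F$-regular. By [SS, Theorem 3.9], these two facts imply that $U$ is globally $F$-regular.

If $A$ is Noetherian, then so is $R$, by Corollary 5.2. Conversely, the ring of functions on any globally $F$-regular variety is split-$F$-regular: split along $\operatorname{div}c$ and take global sections. This gives the last assertion of Theorem B. ∎

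## 6. Finite generation

### Input from the minimal model program

Consider the following statements over $k$.

**$(\mathrm{Res}_d)$** For every projective variety $X$ of dimension $d$ and every proper closed subset $C$, there is a projective birational morphism $\mu\colon Z\to X$ such that $Z$ is regular and $\mu^{-1}(C)\cup\operatorname{Exc}\mu$ is a simple normal crossing (snc) divisor.

**$(\mathrm{FG}_d)$** Let $Z$ be a regular projective variety of dimension $d$. Let $B$ be a $\mathbb Q$-divisor with snc support and coefficients in $[0,1)$. Let $L_0,\dots,L_r$ be divisors and $\ell$ a positive integer such that each $L_i/\ell-(K_Z+B)$ is ample. Then
$$\bigoplus_{n\in\mathbb N^{r+1}}H^0\Big(Z,\sum n_iL_i\Big)$$
is a finitely generated $k$-algebra.

**Proposition 6.1.** *Both statements hold under $(*)$. If $d=3$, $p=5$ and $k$ is perfect, then $(\mathrm{Res}_3)$ and the case $r=0$ of $(\mathrm{FG}_3)$ hold.*

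*Proof.* This collects known results. Resolution in dimension at most three is due to Lipman, Cossart–Piltant and Cossart–Jannsen–Saito; see [BMP+, Proposition 2.14] for this form.

For $(\mathrm{FG}_d)$ we recall the usual deduction, as in [BCHM, Corollary 1.1.9]. By Bertini's theorem [BMP+, Lemma 2.34], write
$$L_i/\ell\sim_{\mathbb Q}K_Z+\Delta_i,\qquad \Delta_i=B+H+H_i,$$
with $H,H_i$ effective ample $\mathbb Q$-divisors and $(Z,\Delta_i)$ klt. Let $\Delta$ range over the convex combinations of the $\Delta_i$. For $d=3$ and $p>5$ we have three facts.

- **(a)** There are finitely many birational contractions $Z\dashrightarrow Z_j$ such that, whenever $K_Z+\Delta$ is pseudo-effective, one of them is a log minimal model of $(Z,\Delta)$. See [BW, Theorem 1.4], and [Sa, §6] over $F$-finite fields.
- **(b)** Within a rational polytope of klt boundaries on a $\mathbb Q$-factorial projective threefold, those with nef adjoint divisor form a rational polytope [BW, Proposition 3.8], [Wa, §3].
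- **(c)** On such a threefold, a nef klt adjoint $\mathbb Q$-divisor with big boundary is semiample. This follows from the base point free theorem [BW, Theorem 1.2], [Wa, Theorem 1.1], after moving a small ample part out of the boundary.

For $d=2$ these facts hold for all $p$, by the cone, contraction and semiampleness theorems of [Ta]. To see (a) and (b), note that ample divisors push forward to ample divisors in the surface program. At each stage, every extremal ray negative for some $K+\Delta$ is therefore $(K+B+H)$-negative. There are only finitely many such rays, and each contraction lowers the Picard number.

Fix $j$. Consider those $\Delta$ for which the pushforward of $K_Z+\Delta$ to $Z_j$ is nef and $Z\dashrightarrow Z_j$ is $(K_Z+\Delta)$-nonpositive. Nonpositivity is a finite set of rational linear conditions. So by (b), these $\Delta$ form a rational polytope.

Sufficiently divisible multiples of its vertices give base point free divisors on $Z_j$, by (c). Their multisection ring is finitely generated, and it agrees with the corresponding ring on $Z$. By (a), every homogeneous element of the ring in $(\mathrm{FG}_d)$ has a power in the image of one of these finitely many rings. Lemma 2.2 finishes the argument.

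The case $d=1$ follows from $d=2$ by passing to $Z\times\mathbb P^1$. When $r=0$, only one minimal model and (c) are needed. For $p=5$ and perfect $k$, these are supplied by [HW1, Theorems 1.2 and 1.3]. ∎

### A log Fano structure with negative coefficients

The next lemma adapts a perturbation of Schwede and Smith [SS] to divisors that need not be effective. The point is that (2.2) controls *every* divisorial valuation of $K$, including those unrelated to $R$.

**Lemma 6.2.** *Suppose $Y$ is regular. There is a $\mathbb Q$-divisor $\Gamma$ on $Y$ such that:*

- *$-(K_Y+\Gamma)$ is ample;*
- *$a(v,Y,\Gamma)>0$ for every divisorial $v$;*
- *$\Gamma$ has nonnegative coefficient along every $E\in\mathcal S$.*

*Proof.* Fix a canonical divisor $K_Y$ and an effective ample divisor $G$ with $G\pm K_Y\ge0$. Take $\psi$ from Lemma 4.2, and put $\Delta=\Delta_\psi$.

By (2.1), $\Delta-G/(q-1)$ is nonnegative along $\mathcal S$. Since $\psi(1)=1$, formulas (2.2) and (2.3) give $K_Y+\Delta\sim_{\mathbb Q}0$ and $a(v,Y,\Delta)\ge0$ for all $v$.

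Choose a rational $\varepsilon>0$ so small that $\lambda:=(1-\varepsilon)/(q-1)>2\varepsilon$. Put
$$\Gamma=(1-\varepsilon)\Big(\Delta-\frac{G}{q-1}\Big)+\varepsilon(G-K_Y).$$
This is nonnegative along $\mathcal S$, and $-(K_Y+\Gamma)\sim_{\mathbb Q}(\lambda-\varepsilon)G$ is ample. Finally, $G-K_Y\le2G$, so
$$\begin{aligned}a(v,Y,\Gamma)&=(1-\varepsilon)\,a(v,Y,\Delta)+\varepsilon\,a(v,Y,0)+\lambda v(G)-\varepsilon v(G-K_Y)\\ &\ge\varepsilon\,a(v,Y,0)>0.\qquad∎\end{aligned}$$

### Proof of Theorem A

By $(\mathrm{Res}_d)$ we may take $Y$ regular. Let $\Gamma$ be as in Lemma 6.2. Choose $U$ as in Proposition 5.1 and disjoint from the negative part of $\Gamma$. By Corollary 5.2, it suffices to show that $R^U$ is finitely generated.

Let $\mu\colon Z\to Y$ be a log resolution of $\operatorname{Supp}\Gamma\cup(Y\setminus U)$. Deleting a closed set of codimension at least two from $U$ does not change $R^U$. So we may regard $U$ as an open subset of $Z$. Let $D$ be the sum of the prime divisors contained in $Z\setminus U$.

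Write $K_Z+\Gamma_Z=\mu^*(K_Y+\Gamma)$. All coefficients of $\Gamma_Z$ are less than $1$. Since $Y$ is regular, there is an effective exceptional divisor $J$ with $-J$ relatively ample. For small rational $\eta>0$, put $\Theta=\Gamma_Z+\eta J$. Then:

- $H:=-(K_Z+\Theta)$ is ample;
- all coefficients of $\Theta$ are less than $1$;
- the negative part of $\Theta$ is supported on $D$.

Choose an effective $\mathbb Q$-divisor $N$ with support exactly $D$ such that $B=\Theta+N$ has coefficients in $[0,1)$. The support of $B$ is snc, and
$$N=K_Z+B+H.$$

Let $\tau\subset\sigma$ be one of the finitely many cones of Proposition 4.1 on which $\mathcal D$ is linear. Choose $m_1,\dots,m_r\in M$ that generate $\tau$ as a cone and for which each $\mathcal D(m_i)$ is integral. Let $D_i$ be the closure in $Z$ of $\mathcal D(m_i)|_U$.

Take $\ell$ so large and divisible that $\ell N$ is integral and every $H+D_i/\ell$ is ample. Put
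$$L_0=\ell N,\qquad L_i=\ell N+D_i\quad(1\le i\le r).$$
By $(\mathrm{FG}_d)$, the ring $\bigoplus_nH^0(Z,\sum n_iL_i)$ is finitely generated. Map it to $R^U$ by sending $f$ in degree $n$ to $f\chi^{n_1m_1+\dots+n_rm_r}$.

Letting $n_0$ grow allows arbitrary poles along $D$. So the image is exactly
$$\bigoplus_{m\in\mathbb Nm_1+\dots+\mathbb Nm_r}R^U_m.$$
This finitely generated subalgebra contains a power of every homogeneous element of $R^U$ with degree in $\tau$. Finitely many cones $\tau$ cover $\sigma$, so Lemma 2.2 shows that $R^U$ is finitely generated.

If $M=0$, only the case $r=0$ was used. Proposition 6.1 now gives all the unconditional cases of Theorem A. ∎

## 7. Applications and an example

The first application is the Conjecture in small codimension, for rings of any dimension.

**Corollary 7.1.** *Let $R$ and $L$ be as in Theorem B, and let $\mathfrak p$ be a prime of $R$. If $d=\operatorname{trdeg}_kL-\operatorname{trdeg}_k\kappa(\mathfrak p)$ satisfies $(*)$, then $R_{\mathfrak p}$ is essentially of finite type over $k$.*

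*Proof.* Lifts of a transcendence basis of $\kappa(\mathfrak p)$ generate a subfield $k'\subset R_{\mathfrak p}$. This field is $F$-finite, and $\operatorname{trdeg}_{k'}L=d$. Apply Theorem A to $R_{\mathfrak p}$ over $k'$, with the trivial grading. ∎

The next result is proved in [DST] for valuations of maximal rational rank, which is the case $d=0$.

**Corollary 7.2.** *Let $\nu$ be an Abhyankar valuation of a function field, centered on a local $k$-subalgebra $A$. Suppose $d=\operatorname{trdeg}_k\kappa_\nu$ satisfies $(*)$. If $\operatorname{gr}_\nu A$ is split-$F$-regular, then it is finitely generated over the residue field of $A$.*

For $p>5$ this covers every nontrivial Abhyankar valuation in transcendence degree at most four.

*Proof.* The value group $\Gamma_\nu$ and the residue field $\kappa_\nu$ of an Abhyankar valuation are finitely generated. The ring $\operatorname{gr}_\nu A$ is a graded subring of $\kappa_\nu[\Gamma_\nu]$, so it has complexity at most $d$. Its degree zero part is the residue field of $A$. Apply Theorem A. ∎

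**Corollary 7.3.** *Let $A$ be a finitely generated, graded, strongly $F$-regular $k$-domain of any dimension, whose complexity satisfies $(*)$. For every divisorial ideal $I\subset A$, the symbolic Rees algebra $\mathcal R=\bigoplus_{j\ge0}I^{(j)}t^j$ is finitely generated.*

*Proof.* The homogeneous localization of $A$ is factorial. So homogeneous primes generate the class group, and we may assume $I$ is homogeneous. Then $\mathcal R$ is $(M\oplus\mathbb Z)$-graded, with the same complexity as $A$. By Theorem A, it suffices to show that $\mathcal R$ is split-$F$-regular.

Let $x=\sum x_jt^j\in\mathcal R$ with $x_n\ne0$. Choose $\phi\in\mathcal C_e(A)$ with $\phi(x_n)=1$ and $q>\deg_tx$. Checking at height one primes gives $\phi(I^{(j)})\subset I^{(\lfloor j/q\rfloor)}$. Define $\Phi(yt^j)=\phi(y)t^{(j-n)/q}$ if $j\equiv n \pmod q$, and $\Phi(yt^j)=0$ otherwise. Then $\Phi\in\mathcal C_e(\mathcal R)$ and $\Phi(x)=1$. ∎

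Let $A$ be a normal finitely generated $k$-domain, and let $S$ be a prime divisor with ideal $\mathfrak p$. The pair $(A,S)$ is *purely $F$-regular* if for each $c\in A\setminus\mathfrak p$ there are $e>0$ and $\phi\in\mathcal C_e(A)$ with $\phi(c)=1$ and $\phi(\mathfrak p)\subset\mathfrak p$.

**Corollary 7.4.** *Suppose $(A,S)$ is purely $F$-regular and $d=\dim A-1$ satisfies $(*)$. Then $\bigoplus_{n\ge0}A(nS)$ is finitely generated. In particular this holds when $\dim A=4$ and $p>5$.*

This is the algebra whose finite generation constructs a pl-flip over $\operatorname{Spec}A$. Purely $F$-regular pl-flips in dimension three are due to Hacon and Xu [HX]. Hacon and Witaszek treat certain fourfold pl-flips with an ample divisor in the boundary [HW2]. The proof below uses Shokurov's restricted algebra [Sh], and needs no resolution in dimension four.

*Proof.* Put $\mathcal G=\bigoplus_{n\in\mathbb Z}A(nS)/A((n-1)S)$. This is a graded subring of $\kappa(\mathfrak p)[t^{\pm1}]$. All its graded pieces are nonzero and $\mathcal G_0=A/\mathfrak p$, so it has complexity $d$.

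Let $\phi\in\mathcal C_e(A)$ preserve $\mathfrak p$. It then preserves both $A_{\mathfrak p}$ and $\mathfrak pA_{\mathfrak p}$. Hence it maps $A(qnS)$ into $A(nS)$, and $A((qn-1)S)$ into $A((n-1)S)$. It therefore induces $\Phi\in\mathcal C_e(\mathcal G)$, defined to be zero in degrees not divisible by $q$.

Let $0\ne x\in\mathcal G$. Choose a homogeneous $y$ such that $xy$ has a nonzero degree zero component, represented by $c\in A\setminus\mathfrak p$. Choose $\phi$ preserving $\mathfrak p$ with $\phi(c)=1$, and with $q$ larger than the absolute values of all degrees occurring in $xy$. Then $\Phi(xy)=1$. So $\mathcal G$ is split-$F$-regular.

By Theorem A, $\mathcal G$ is finitely generated, and hence so is $\mathcal G_{\ge0}$. Lift its homogeneous generators, and add the element $1\in A(S)$ in degree one. By induction on the degree, these generate $\bigoplus_{n\ge0}A(nS)$ over $A$. ∎

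A domain is *$F$-pure-regular* if for each $c\neq0$ some map $R\to F^e_*R$, $1\mapsto F^e_*c$, is pure. For the monoid algebras $k[\sigma\cap M]$, this is equivalent to split-$F$-regularity [DST]. In complexity one it no longer implies Noetherianity.

**Example 7.5.** Let $k$ be algebraically closed, and put
$$R=k[y]\big[\,x/h : 0\ne h\in k[y]\text{ squarefree}\,\big]\subset k(x,y).$$
Rings of this kind go back to Eakin and Silver. Graded by degree in $x$, the ring $R$ has complexity one. It is not Noetherian, because $R_1$ is not a finite module over $R_0=k[y]$. We show that it is $F$-pure-regular.

The ring $R$ is the directed union of the polynomial rings $B_h=k[y,z_h]$, where $z_h=x/h$. Let
$$c=\sum_{j\le n}g_j(y)z_{h_0}^j,\qquad g_n\ne0,$$
and fix $q>n+\deg g_n$. Let $h=h_0h_1$ be squarefree, and let $(\alpha,\beta)\in k^2$.

Expand $c$ in powers of $z_h-\beta$. The coefficient of $(z_h-\beta)^n$ is $g_nh_1^n$, which vanishes at $\alpha$ to order less than $q$. Hence
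$$c\notin\big((y-\alpha)^q,(z_h-\beta)^q\big).$$
Since $F^e_*B_h$ is free over $B_h$, the map $B_h\to F^e_*B_h$, $1\mapsto F^e_*c$, splits. The same $e$ works for all these $h$, so the direct limit $R\to F^e_*R$ is pure.

## References

- [AH] K. Altmann, J. Hausen, *Polyhedral divisors and algebraic torus actions*, Math. Ann. 334 (2006).
- [AIS] P. Achinger, N. Ilten, H. Süß, *F-split and F-regular varieties with a diagonalizable group action*, J. Algebraic Geom. 26 (2017).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [Bi] C. Birkar, *Existence of flips and minimal models for 3-folds in char p*, Ann. Sci. Éc. Norm. Supér. 49 (2016).
- [BMP+] B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, *Globally +-regular varieties and the minimal model program for threefolds in mixed characteristic*, Publ. Math. IHÉS 138 (2023).
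- [Bo] N. Bourbaki, *Commutative Algebra*, Chapters 1–7.
- [BW] C. Birkar, J. Waldron, *Existence of Mori fibre spaces for 3-folds in char p*, arXiv:1410.4511.
- [dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
- [DS1] R. Datta, K. E. Smith, *Frobenius and valuation rings*, Algebra Number Theory 10 (2016).
- [DS2] R. Datta, K. E. Smith, *Excellence in prime characteristic*, Contemp. Math. 712 (2018).
- [DST] R. Datta, K. Schwede, K. Tucker, *Finite generation of split-F-regular monoid algebras*, arXiv:2402.16974.
- [DW] O. Das, J. Waldron, *On the log minimal model program for 3-folds over imperfect fields of characteristic p>5*, arXiv:1911.04394.
- [HW1] C. Hacon, J. Witaszek, *The minimal model program for threefolds in characteristic five*, arXiv:1911.12895.
- [HW2] C. Hacon, J. Witaszek, *On the relative minimal model program for fourfolds in positive and mixed characteristic*, Forum Math. Pi 11 (2023).
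- [HX] C. Hacon, C. Xu, *On the three dimensional minimal model program in positive characteristic*, J. Amer. Math. Soc. 28 (2015).
- [Ke] D. Keeler, *Ample filters of invertible sheaves*, J. Algebra 259 (2003).
- [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge, 1998.
- [Ko] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge, 2013.
- [Lo] P. Lorenzen, *Abstrakte Begründung der multiplikativen Idealtheorie*, Math. Z. 45 (1939).
- [LP] S. Lee, S. Pande, *The F-signature function on the big cone*, arXiv:2609.36321.
- [Po] T. Polstra, *A theorem about maximal Cohen–Macaulay modules*, Int. Math. Res. Not. (2022).
- [Sa] K. Sato, *Boundedness of weak Fano threefolds with fixed Gorenstein index in positive characteristic*, arXiv:2403.02596.
- [Sh] V. V. Shokurov, *Prelimiting flips*, Proc. Steklov Inst. Math. 240 (2003).
- [SS] K. Schwede, K. E. Smith, *Globally F-regular and log Fano varieties*, Adv. Math. 224 (2010).
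- [Ta] H. Tanaka, *Minimal model program for excellent surfaces*, Ann. Inst. Fourier 68 (2018); *Abundance theorem for surfaces over imperfect fields*, Math. Z. 295 (2020).
- [Wa] J. Waldron, *Mori fibre spaces for 3-folds over imperfect fields*, arXiv:2303.00615.
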